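\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\title[Directed polymers on groups]{Freezing and replica symmetry breaking for directed polymers on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study directed polymers in a Gaussian environment on a finitely generated group. On every group of exponential growth, and at every temperature, we prove that the free energy is given by a one-step replica symmetry breaking formula. This extends the Derrida--Spohn solution for trees, and it determines the growth rates of the fractional moments of the partition function and of the endpoint distribution. On every nonamenable group we also prove that (i) the logarithm of the partition function has bounded fluctuations; and (ii) with probability bounded away from zero, two samples from the Gibbs measure part after a bounded time and never meet again. Amenability is therefore necessary for localization around a single favorite path.
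\end{abstract}

\maketitle

\section{Introduction}

At low temperature, a disordered system settles into a small number of favorable states. Bates and Chatterjee \cite{BC} proved this for a very general class of Gaussian models: nearly all of the Gibbs measure is carried by boundedly many balls in the overlap metric. Their theorem does not say whether there is one such state or many, and they ask what decides between these alternatives. The second one is replica symmetry breaking.

Directed polymers are a natural setting for this question, because the answer should depend on the space in which the polymer moves. On $\Z^d$ one expects a single favorite path. On a tree, Derrida and Spohn \cite{DS} found that the model freezes. Its free energy solves a one-parameter variational problem, and its Gibbs measure is shared among many paths that separate near the root. That solution rests on the fact that two paths which have separated can never meet again. This fails for a walk that can retrace its steps, and it fails more seriously on a graph with cycles.

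We show that much of the tree picture survives with no tree-like structure at all. Exponential volume growth is enough for the variational formula, and nonamenability is enough for the separation of replicas. Neither result has any restriction on the temperature.

Sections~\ref{sec:model}--\ref{sec:results} contain the model, the notation, the motivation and the results. Examples and earlier work are discussed in Section~\ref{sec:applications}.

\subsection{Model and assumptions}\label{sec:model}
Let $\Gamma$ be an infinite group with identity $o$, generated by a finite set $S=S^{-1}$. Let $K$ be a probability measure with support $S$, not necessarily symmetric. Write $P_n$ for the law of the walk $\sigma_0=o$, $\sigma_i=\sigma_{i-1}s_i$, $1\le i\le n$, whose steps $s_i$ are independent with law $K$. The environment $g=(g(i,x):i\ge1,\,x\in\Gamma)$ consists of independent standard normal variables, and has law $\P$. For $\beta>0$, set
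\[
H_n(\sigma)=\sum_{i=1}^n g(i,\sigma_i),\qquad
Z_n=\sum_\sigma e^{\beta H_n(\sigma)}P_n(\sigma),\qquad
\mu_n(\sigma)=\frac{e^{\beta H_n(\sigma)}P_n(\sigma)}{Z_n}.
\]
The free energy $p(\beta)=\lim_n n^{-1}\log Z_n$ exists almost surely and in $L^1$ (Lemma~\ref{lem:free}).

We use two geometric conditions.
\begin{itemize}
\item The group has \emph{exponential growth} if
\[
h:=\lim_{n\to\infty}\frac1n\log|S^n|>0,
\]
where $S^n$ is the set of products of $n$ elements of $S$.
\item The group is \emph{nonamenable} if the operator $(Pv)(x)=\sum_yK(y)v(xy)$ on $\ell^2(\Gamma)$ has norm $\rho<1$.
\end{itemize}
The second definition agrees with the usual one by Kesten's theorem \cite{Kesten}. Indeed, $P^*P$ is the operator of a symmetric walk whose steps generate a subgroup of index at most two. Every nonamenable group has exponential growth, but the converse is false.

\subsection{Notation}
We write $\langle\cdot\rangle$ for the average over independent samples $\sigma^1,\sigma^2,\dots$ from $\mu_n$. The overlap and the associated balls are
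\[
\RR(\sigma,\sigma')=\frac1n\sum_{i=1}^n\one_{\{\sigma_i=\sigma'_i\}},\qquad
\BB(\zeta,\delta)=\{\sigma:\RR(\zeta,\sigma)\ge\delta\}.
\]
The center $\zeta$ may be any sequence in $\Gamma$. We abbreviate $\RR_{j,k}=\RR(\sigma^j,\sigma^k)$.

For $s\le t$, the point-to-point partition function is
\[
Z_{s,t}(x,y)=\sum_{\substack{\sigma_s,\dots,\sigma_t\\ \sigma_s=x,\ \sigma_t=y}}\ \prod_{i=s+1}^tK(\sigma_{i-1}^{-1}\sigma_i)\,e^{\beta g(i,\sigma_i)},
\]
and $Z_{s,t}(x,\star)=\sum_yZ_{s,t}(x,y)$. We put $Z_n(x)=Z_{0,n}(o,x)$ and
\[
W_n(\alpha)=\sum_{x\in S^n}Z_n(x)^\alpha,\qquad
A_n(\alpha)=\E W_n(\alpha),\qquad
M_n=\max_xZ_n(x).
\]
Finally, $a_n=\E\log Z_n$, $K_\ell$ is the law of $\sigma_\ell$ under $P_\ell$, and $b=-\log\min_{s\in S}K(s)$. Constants never depend on $n$.

\subsection{Motivation}
For $0<\alpha\le1$ the sequence $A_n(\alpha)$ is submultiplicative, so we may define
\begin{equation}\label{eq:Phi}
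\Phi(\alpha)=\Phi(\alpha,\beta):=\lim_{n\to\infty}\frac1n\log A_n(\alpha)=\inf_{n\ge1}\frac1n\log A_n(\alpha).
\end{equation}
Since $Z_n^\alpha\le W_n(\alpha)$, Jensen's inequality gives
\begin{equation}\label{eq:upper}
p(\beta)\le\inf_{0<\alpha\le1}\frac{\Phi(\alpha)}{\alpha}.
\end{equation}
This is the cascade bound of Comets and Vargas \cite{CV}. In the language of spin glasses it is a one-step replica symmetry breaking bound, with Parisi parameter $\alpha$.

On a $k$-ary tree, $\Phi(\alpha)=(1-\alpha)\log k+\alpha^2\beta^2/2$, and equality in \eqref{eq:upper} is the Derrida--Spohn formula. At low temperature the minimizer $m=\sqrt{2\log k}/\beta$ is the parameter of the Poisson--Dirichlet law of the Gibbs weights.

Equality also holds on $\Z^d$ \cite{CV}, for a degenerate reason that applies whenever $h=0$. In that case $W_n(\alpha)=e^{o(n)}Z_n^\alpha$, so Gaussian concentration gives $\Phi(\alpha)\le\alpha p(\beta)+\alpha^2\beta^2/2$, and one lets $\alpha\to0$. If $h>0$, then $\Phi(\alpha)/\alpha$ diverges as $\alpha\to0$ and this argument gives nothing. Equality in \eqref{eq:upper} then says that a moment of some fixed positive order already grows at the quenched rate. This is what we mean by freezing.

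\subsection{Results}\label{sec:results}
Our main theorem states that \eqref{eq:upper} is always an equality. It also shows that $\Phi$ describes typical environments to the left of its minimizer, and rare environments to the right.

\begin{thm}\label{thm:formula}
Suppose that $\Gamma$ has exponential growth, and let $\beta>0$. Then $\Phi(\alpha)/\alpha$ attains its minimum on $(0,1]$. If $m=m(\beta)$ is the smallest minimizer, then
\begin{equation}\label{eq:formula}
p(\beta)=\frac{\Phi(m)}{m},\qquad m\ge\frac{h}{p(\beta)+b}.
\end{equation}
Moreover, for each $\alpha\in(0,1]$,
\begin{align}
\lim_{n\to\infty}\frac1n\log\E Z_n^\alpha&=
\begin{cases}\alpha p(\beta),&\alpha\le m,\\ \Phi(\alpha),&\alpha\ge m,\end{cases}\label{eq:annealed}\\
\lim_{n\to\infty}\frac1n\log\sum_x\mu_n(\sigma_n=x)^\alpha&=
\begin{cases}\Phi(\alpha)-\alpha p(\beta),&\alpha\le m,\\ 0,&\alpha\ge m,\end{cases}
\qquad\text{a.s.}\label{eq:quenched}
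\end{align}
\end{thm}

The limit in \eqref{eq:quenched} is positive exactly when $\alpha<m$. This matches, on the exponential scale, the summability threshold of Poisson--Dirichlet weights with parameter $m$.

We turn to the overlap. As in \cite{BC}, we use the low temperature condition
\begin{equation}\label{eq:low}
p\text{ is differentiable at }\beta,\quad\text{and}\quad q:=1-\frac{p'(\beta)}{\beta}>0.
\end{equation}
By Lemma~\ref{lem:free} and convexity, it holds for all but countably many $\beta>\sqrt{2\log|S|}$. Under \eqref{eq:low} we have $\E\langle\RR_{1,2}\rangle\to q$ \cite[Corollary 3.10]{BC}. The next result shows that overlaps strictly larger than $q$ cost no free energy.

\begin{thm}\label{thm:overlap}
Suppose that $\Gamma$ has exponential growth and that \eqref{eq:low} holds. Then $q\le1-m$, and for every $u<q/(1-m)$,
\[
\lim_{n\to\infty}\frac1n\log\langle\one_{\{\RR_{1,2}\ge u\}}\rangle=0\quad\text{a.s.}
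\]
\end{thm}

Thus an arbitrarily weak attraction between two replicas makes their overlap jump from the mean value $q$ to at least $q/(1-m)$. This is the thermodynamic signature of replica symmetry breaking proposed by Parisi and Virasoro \cite{PV}.

On nonamenable groups we can pass from the exponential scale to quantities of order one.

\begin{thm}\label{thm:tight}
Suppose that $\Gamma$ is nonamenable, and let $\beta>0$. There are $c,C>0$ such that
\[
\P\big(|\log Z_n-\E\log Z_n|\ge t\big)\le Ce^{-ct}\quad\text{for all }n\ge0,\ t\ge0.
\]
\end{thm}

\begin{thm}\label{thm:split}
Suppose that $\Gamma$ is nonamenable, and let $\beta>0$.
\begin{itemize}
\item[(a)] For every $j\ge2$ there are $\ell\ge1$ and $c_j>0$ such that, for all $n\ge\ell$,
\[
\E\mu_n^{\otimes j}\big(\sigma^1_i,\dots,\sigma^j_i\text{ are distinct for every }i\in[\ell,n]\big)\ge c_j.
\]
\item[(b)] There are $c,\varepsilon_0>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$, and let $k\ge1$ and $\delta>0$ satisfy $k/\delta\le\varepsilon^{-c}$. Then for all large $n$, with probability at least $1-\varepsilon^c$,
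\[
\sup_{\zeta^1,\dots,\zeta^k}\mu_n\Big(\bigcup_{i=1}^k\BB(\zeta^i,\delta)\Big)<1-\varepsilon.
\]
\end{itemize}
\end{thm}

Part (b) complements \cite[Theorem 1.3]{BC}. That theorem says that under \eqref{eq:low}, some $k(\varepsilon)$ balls with parameter $\delta(\varepsilon)$ do carry mass $1-\varepsilon$, with probability at least $1-\varepsilon$. The ratio $k/\delta$ is the natural count of favorite paths, because one center can divide its time among about $1/\delta$ disjoint paths. We see that this count must grow at least like a power of $1/\varepsilon$.

\begin{cor}\label{cor:rsb}
Suppose that $\Gamma$ is nonamenable and that \eqref{eq:low} holds. Then every subsequential limit of the law of $\RR_{1,2}$ under $\E\mu_n^{\otimes2}$ has mean $q>0$ and an atom at $0$. Moreover, $\liminf_n\Var\langle\RR_{1,2}\rangle>0$.
\end{cor}

Problems 1, 2 and 6 in \cite[Section 1.7]{BC} ask for conditions under which there is one localizing region, $\RR_{1,2}$ stays away from zero, and $\langle\RR_{1,2}\rangle$ concentrates. For polymers on groups, with regions counted as above, our results show that amenability is necessary for each of the three.

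\subsection{Applications}\label{sec:applications}

\subsubsection{Nonamenable groups}
All of the results apply to free groups, to lattices in hyperbolic spaces, and to products of these with $\Z^d$. For polymers directed away from the root of a tree, the free energy was computed in \cite{DS,BPP}, and the Gibbs weights and the overlap were identified in \cite{BRV,Jag}. Polymers on general graphs were studied by Cosco, Seroussi and Zeitouni \cite{CSZ}, whose main concern is the transition between weak and strong disorder.

The closest predecessor of Theorem~\ref{thm:tight} is due to Benjamini and Zeitouni \cite{BZ}. They extended the argument of Dekking and Host \cite{DH} to prove tightness for first passage percolation on a class of graphs that includes hyperbolic lattices. We replace their geometric hypothesis by a spectral one.

\subsubsection{Amenable groups of exponential growth}
Theorems~\ref{thm:formula} and~\ref{thm:overlap} also cover the lamplighter group over $\Z$ and the solvable Baumslag--Solitar groups of exponential growth. Simple random walk on these groups has zero speed and zero entropy. The polymer freezes nevertheless.

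\subsubsection{The lattice $\Z^d$}
Our theorems do not apply when $h=0$. On $\Z^d$, localization around finitely many favorite paths was established in \cite{BC,Bates} under \eqref{eq:low}. Li, Sun, Wei and Zhang \cite{LSWZ} have extended it to general environments and to the whole strong disorder phase.

\subsection{Open problems}
The results above stop short of a complete description of the Gibbs measure. In particular, we have not settled the following.
\begin{enumerate}
\item On a nonamenable group, does the law of the overlap converge to $m\delta_0+(1-m)\delta_{q/(1-m)}$, with Poisson--Dirichlet weights? We prove that there is an atom at zero, but we do not identify its mass.
\item Do Theorems~\ref{thm:tight} and~\ref{thm:split} hold on every group of exponential growth?
\item Can replica symmetry be broken on a group of intermediate growth?
\item Is $\Phi$ differentiable, and is the minimizer of $\Phi(\alpha)/\alpha$ unique? Our proofs assume neither.
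\end{enumerate}

\section{Proof sketches}

\subsection{Proof sketch of Theorem~\ref{thm:formula}}
On a tree, one bounds a moment of $W_n(\alpha)$ by sorting pairs of paths according to the time at which they separate. On a group we sort them by their \emph{last} meeting. After that time the two paths are disjoint, although the two families over which we sum are far from independent. The main observation is that a concave function of a sum over disjoint pairs can only increase in expectation if the second path is given an environment of its own. We obtain the same moment bound as on a tree (Proposition~\ref{prop:tree}).

This bound has two consequences. For $\alpha\le m$, the sum $W_n(\alpha)$ is typically as large as its mean, on the exponential scale. For $\alpha\ge m$, the mean of $W_n(\alpha)$ comes from its largest term. At $\alpha=m$ both statements hold.

Write $p^*=\Phi(m)/m$. The first statement supplies, at time $N$, some number $j$ of endpoints at which the logarithm of the partition function is about $p^*N-m^{-1}\log j$. The second supplies a block of fixed length $\ell$ which, with some probability $\pi$, contributes about $p^*\ell+m^{-1}\log(1/\pi)$. Among $j$ independent trials, one should see $k$ such blocks in a row, where $j\pi^k\approx1$. The gain from these blocks then cancels the deficit $m^{-1}\log j$.

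The trials are not independent, and we know nothing about the geometry of the $j$ endpoints. We deal with this by discarding most of them at random. The survivors are so sparse that they rarely come near one another (Lemma~\ref{lem:cloud}).

\subsection{Proof sketch of Theorem~\ref{thm:overlap}}
For $\alpha<m$, tilting the environment by $Z_n^\alpha$ does not change the energy per step. Gaussian integration by parts then forces the mean overlap to rise to $q/(1-\alpha)$. The tilt has subexponential cost, so concentration transfers the conclusion to typical environments.

\subsection{Proof sketch of Theorems~\ref{thm:tight} and~\ref{thm:split}}
On a nonamenable group, averaging a function of the environment over $k$ steps of the walk reduces its variance by a factor $\rho^{2k}$. An event of probability $w$ can therefore be found within $O(\log(1/w))$ steps of the origin. The polymer can reach it at a cost of the same order, and this yields exponential tails.

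Two polymers that meet have the same future in law. Their chance of meeting is thus at most the Hellinger affinity of their endpoint distributions. This affinity is an inner product, so it too is made small by averaging over the starting points. By Theorem~\ref{thm:tight}, the polymer from the origin gives a non-negligible weight to most of these starting points.

\section{General preliminaries}

\subsection{Concentration and the free energy}
Each $H_n(\sigma)$ is a $\sqrt n$-Lipschitz function of $g$. Hence $\log Z_n$ is $\beta\sqrt n$-Lipschitz, and $\log W_n(\alpha)$ is $\alpha\beta\sqrt n$-Lipschitz. The Gaussian concentration inequality states that $\P(|F-\E F|\ge t)\le2e^{-t^2/2L^2}$ for every $L$-Lipschitz $F$. It has the following immediate consequences.

\begin{lemma}\label{lem:conc}
Let $F_n$ be $C\sqrt n$-Lipschitz functions of $g$.
\begin{itemize}
\item[(a)] $(F_n-\E F_n)/n\to0$ almost surely and in $L^1$.
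\item[(b)] If $\P(F_n\ge t_n)\ge e^{-o(n)}$, then $\E F_n\ge t_n-o(n)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:free}
For all $n,k\ge0$,
\begin{equation}\label{eq:increments}
\E\frac{Z_{n+k}}{Z_n}=e^{\beta^2k/2},\qquad a_n+a_k\le a_{n+k}\le a_n+\frac{\beta^2k}{2}.
\end{equation}
Consequently $n^{-1}\log Z_n$ converges almost surely and in $L^1$ to a convex function $p(\beta)$, and
\[
0\le p(\beta)\le\min\big\{\beta^2/2,\ \beta\sqrt{2\log|S|}\big\}.
\]
\end{lemma}

\begin{proof}
We have $Z_{n+k}/Z_n=\sum_x\mu_n(\sigma_n=x)Z_{n,n+k}(x,\star)$. Each $Z_{n,n+k}(x,\star)$ has the law of $Z_k$ and is independent of $\mu_n$. This gives the identity in \eqref{eq:increments}, and both inequalities follow from Jensen's inequality. Convergence follows from superadditivity and Lemma~\ref{lem:conc}(a). For the last bound, use $\log Z_n\le\beta\max_\sigma H_n(\sigma)$, where the maximum is over $|S|^n$ centered Gaussians of variance $n$.
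\end{proof}

In particular, the model satisfies assumptions (A1)--(A4) of \cite{BC}.

\subsection{The function $\Phi$}
For $0<\alpha\le1$, subadditivity of $t\mapsto t^\alpha$ gives
\[
Z_{n+k}(y)^\alpha\le\sum_xZ_n(x)^\alpha Z_{n,n+k}(x,y)^\alpha.
\]
Hence $A_{n+k}(\alpha)\le A_n(\alpha)A_k(\alpha)$, which justifies \eqref{eq:Phi}.

\begin{lemma}\label{lem:Phi}
\begin{itemize}
\item[(a)] The functions
\[
\frac1n\log A_n(\alpha),\qquad\frac1n\E\log W_n(\alpha),\qquad\frac1n\log\E M_n^\alpha
\]
are Lipschitz in $\alpha$ on compact subsets of $(0,2)$, uniformly in $n$.
\item[(b)] $\Phi$ is convex and continuous on $(0,1]$, and $\Phi(\alpha)\ge h-\alpha b$. For fixed $\alpha$ it is continuous in $\beta$.
\item[(c)] If $h>0$, then $\Phi(\alpha)/\alpha$ has a smallest minimizer $m\in(0,1]$. It is nonincreasing on $(0,m]$ and nondecreasing on $[m,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Keeping one path shows that $\E\log Z_n(x)\ge-bn$ for each $x\in S^n$. Also $\E Z_n^2\le e^{2\beta^2n}$. The three functions in (a) are therefore between $-2b$ and $\log|S|+2\beta^2$ on $[0,2]$. They are convex, and (a) follows.

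Convexity and continuity in $\alpha$ pass to the limit $\Phi$. Jensen's inequality gives $A_n(\alpha)\ge|S^n|e^{-\alpha bn}$, which is the lower bound in (b). Each $Z_n(x)^\alpha$ is log-convex in $\beta$. Hence $\Phi(\alpha,\cdot)$ is convex and finite, and so continuous.

If $h>0$, then $\Phi(\alpha)/\alpha\to\infty$ as $\alpha\to0$, so a smallest minimizer exists. The monotonicity holds because $u\mapsto u\Phi(1/u)$ is convex on $[1,\infty)$.
\end{proof}

\subsection{The spectral gap}
For $x\in\Gamma$, define the shifted environment $(\tau_xg)(i,y)=g(i,xy)$. The next lemma is a known property of Bernoulli actions; see \cite{KT} and \cite[Section 2]{LN}. In the Gaussian case the proof is short.

\begin{lemma}\label{lem:gap}
For every $F\in L^2(\P)$ and $\ell\ge1$,
\[
\Var\Big(\sum_xK_\ell(x)\,F\circ\tau_x\Big)\le\rho^{2\ell}\Var F.
\]
\end{lemma}

\begin{proof}
The shifts preserve each Wiener chaos, so we may assume that $F$ belongs to the chaos of order $j\ge1$. Then $F$ corresponds isometrically to a symmetric function $f\in\ell^2((\mathbb N\times\Gamma)^j)$, and $F\circ\tau_x$ corresponds to $w\mapsto f(x^{-1}w)$. Here $\Gamma$ acts by left multiplication on all the spatial coordinates.

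This action is free. On the orbit of a point $w$, put $v(y)=f(y^{-1}w)$. Then
\[
\sum_xK_\ell(x)f(x^{-1}y^{-1}w)=\sum_xK_\ell(x)v(yx)=(P^\ell v)(y).
\]
Now use $\|P^\ell v\|\le\rho^\ell\|v\|$ and sum over the orbits.
\end{proof}

\section{Proof of Theorem~\ref{thm:formula}}

Throughout this section, $h>0$ and $m$ is as in Lemma~\ref{lem:Phi}(c).

\subsection{A tree inequality for fractional moments}
The following bound is an analogue of the tree-graph inequality of Aizenman and Newman \cite{AN}. Its proof combines the site-by-site splitting of van den Berg and Kesten \cite{BK} with the moment computation of Kahane and Peyri\`ere \cite{KP}. Related comparisons of partition functions in the concave order appear in \cite{Junk}.

\begin{prop}\label{prop:tree}
If $0<\alpha\le1$ and $1\le r\le2$, then
\begin{equation}\label{eq:tree}
\E\,W_n(\alpha)^r\le\sum_{s=0}^nA_s(\alpha r)\,A_{n-s}(\alpha)^r.
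\end{equation}
\end{prop}

\begin{proof}
Expand $Z_{s,n}(z,x)Z_{s,n}(z,y)$ as a sum over pairs of paths. Let $D_{s,z}(x,y)$ be the part of this sum coming from pairs that are at different sites at each of the times $s+1,\dots,n$. In particular, $D_{n,z}(x,y)=\one_{\{x=y=z\}}$. We claim that
\begin{equation}\label{eq:decouple}
\E D_{s,z}(x,y)^\alpha\le\E Z_{s,n}(z,x)^\alpha\cdot\E Z_{s,n}(z,y)^\alpha.
\end{equation}

Write $\xi_a=e^{\beta g(a)}$ for a space-time site $a$, and let $\xi'$ be an independent copy of $\xi$. Go through the finitely many relevant sites one at a time. At site $a$, replace $\xi_a$ by $\xi'_a$ in the weight of the second path only. No pair in the sum uses $a$ twice. So, given the variables at all other sites, this step changes the sum from
\[
u+(v+w)\xi_a\qquad\text{to}\qquad u+v\xi_a+w\xi'_a,
\]
for some $u,v,w\ge0$. The second expression is a convex combination of $u+(v+w)\xi_a$ and $u+(v+w)\xi'_a$, which have the same conditional law. Since $t\mapsto t^\alpha$ is concave, the step does not decrease the $\alpha$th moment.

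After all the replacements, the two paths see independent environments. Dropping the constraint that they be disjoint gives \eqref{eq:decouple}. Summing over $x$ and $y$, we find that $U_{s,z}:=\sum_{x,y}D_{s,z}(x,y)^\alpha$ satisfies
\begin{equation}\label{eq:U}
\E U_{s,z}\le A_{n-s}(\alpha)^2.
\end{equation}

Now sort pairs of paths from the origin by their last common point $(s,z)$:
\[
Z_n(x)Z_n(y)=\sum_{s=0}^n\sum_zZ_s(z)^2D_{s,z}(x,y).
\]
Raise this identity to the power $\alpha$, sum over $x$ and $y$, and raise the result to the power $r/2$. Both powers are subadditive, so
\[
W_n(\alpha)^r\le\sum_{s=0}^n\sum_zZ_s(z)^{\alpha r}\,U_{s,z}^{r/2}.
\]
The variables $Z_s(z)$ and $U_{s,z}$ are independent. By Jensen's inequality and \eqref{eq:U}, $\E U_{s,z}^{r/2}\le A_{n-s}(\alpha)^r$. This proves \eqref{eq:tree}.
\end{proof}

For fixed $\gamma\in(0,1]$ and $\varepsilon>0$, we have $A_s(\gamma)\le Ce^{(\Phi(\gamma)+\varepsilon)s}$ for all $s\ge0$. Therefore, when $\alpha r\le1$, Proposition~\ref{prop:tree} gives
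\begin{equation}\label{eq:rate}
\E\,W_n(\alpha)^r\le\exp\big(n\max\{\Phi(\alpha r),\,r\Phi(\alpha)\}+o(n)\big).
\end{equation}

\subsection{The two sides of the minimizer}

\begin{prop}\label{prop:left}
If $0<\alpha\le m$, then $n^{-1}\log W_n(\alpha)\to\Phi(\alpha)$ almost surely.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:conc}(a), it is enough to show that $n^{-1}\E\log W_n(\alpha)\to\Phi(\alpha)$. By Lemma~\ref{lem:Phi}(a), we may assume $\alpha<m$. The upper bound is Jensen's inequality.

For the lower bound, choose $r\in(1,2]$ with $\alpha r\le m$, and write $W=W_n(\alpha)$. Lemma~\ref{lem:Phi}(c) gives $\Phi(\alpha r)\le r\Phi(\alpha)$, so $\E W^r\le e^{o(n)}(\E W)^r$ by \eqref{eq:rate}. H\"older's inequality gives
\[
\tfrac12\E W\le\E\big[W\one_{\{W\ge\E W/2\}}\big]\le(\E W^r)^{1/r}\,\P\big(W\ge\tfrac12\E W\big)^{1-1/r}.
\]
Hence $\P(W\ge\E W/2)\ge e^{-o(n)}$. By Lemma~\ref{lem:conc}(b), $\E\log W\ge n\Phi(\alpha)-o(n)$.
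\end{proof}

\begin{prop}\label{prop:right}
If $m<1$ and $m\le\gamma\le1$, then $n^{-1}\log\E M_n^\gamma\to\Phi(\gamma)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:Phi}(a), we may assume $\gamma>m$. The upper bound holds because $M_n^\gamma\le W_n(\gamma)$.

For the lower bound, let $\alpha=\max\{m,\gamma/2\}$ and $r=\gamma/\alpha\in(1,2]$. This time Lemma~\ref{lem:Phi}(c) gives $r\Phi(\alpha)\le\Phi(\gamma)$, so $\E W_n(\alpha)^r\le e^{n\Phi(\gamma)+o(n)}$ by \eqref{eq:rate}. Since $W_n(\gamma)\le W_n(\alpha)M_n^{\gamma-\alpha}$, H\"older's inequality yields
\[
e^{n\Phi(\gamma)}\le A_n(\gamma)\le\big(\E W_n(\alpha)^r\big)^{1/r}\big(\E M_n^\gamma\big)^{1-1/r}.
\]
It follows that $\E M_n^\gamma\ge e^{n\Phi(\gamma)-o(n)}$.
\end{proof}

\subsection{Selection from a large population}
Fix an integer $\ell\ge1$ and $t\in\R$, and let $\pi=\P(\log M_\ell\ge t)$. Call a space-time point $(s,x)$ \emph{good} if $\max_yZ_{s,s+\ell}(x,y)\ge e^t$. Its \emph{successor} is then the maximizing $y$, with ties broken by a fixed ordering of the possible values of $x^{-1}y$.

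A \emph{$k$-chain} from $(N,x_0)$ is a sequence $x_0,\dots,x_k$ such that $(N+i\ell,x_i)$ is good, with successor $x_{i+1}$, for each $0\le i<k$. If there is such a chain, then
\begin{equation}\label{eq:chain}
Z_{N,N+k\ell}(x_0,\star)\ge e^{kt}.
\end{equation}
Let $B$ be the ball of radius $2\ell$ about $o$ in the word metric.

\begin{lemma}\label{lem:cloud}
Let $V\subset\Gamma$ be a deterministic finite set, and let $k\ge1$. Suppose that $|V|\pi^k\ge T\ge1$. Then with probability at least $1-(4+2k|B|)T^{-1/2}$, there is a $k$-chain from $(N,x)$ for some $x\in V$.
\end{lemma}

\begin{proof}
Let $Q(y)$ be the probability that $(0,o)$ is good with successor $y$, so that $\sum_yQ(y)=\pi$. Put a particle at each point of $V$ independently with probability $\theta=T^{-1/2}$.

The particles evolve in stages $i=0,\dots,k-1$. At stage $i$, call a living particle \emph{isolated} if no other living particle is within distance $2\ell$ of it. An isolated particle at $x$ moves to the successor of $(N+i\ell,x)$ if that point is good, and dies otherwise. A particle that is not isolated follows the same rule, but uses a fresh independent copy of the environment.

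A particle at $x$ reads only those variables whose time is in $(N+i\ell,N+(i+1)\ell]$ and whose site is within distance $\ell$ of $x$. Different isolated particles therefore read disjoint sets of variables. So, given the past, all living particles move independently according to $Q$. It follows that the trajectories are independent killed random walks with step distribution $Q$.

Let $X$ be the number of particles that survive all $k$ stages. It is binomial with mean $\lambda=\theta|V|\pi^k\ge T^{1/2}$. By Chebyshev's inequality,
\[
\P(X\le\lambda/2)\le4T^{-1/2}.
\]

Let $X'$ be the number of survivors that failed to be isolated at some stage. Condition on the trajectory of one particle, and let $z$ be its position at stage $i$. The expected number of other particles in $zB$ at that stage is at most
\[
\theta\sum_{y\in zB}\sum_{x\in V}Q^{*i}(x^{-1}y)\le\theta|B|.
\]
Hence $\E X'\le\lambda k\theta|B|$, and by Markov's inequality,
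\[
\P(X'\ge\lambda/2)\le2k|B|T^{-1/2}.
\]
If $X>\lambda/2>X'$, then some survivor was isolated at every stage. Its trajectory is a $k$-chain in the original environment.
\end{proof}

\begin{prop}\label{prop:lower}
$p(\beta)\ge\Phi(m)/m$.
\end{prop}

\begin{proof}
If $m=1$, this is Proposition~\ref{prop:left}, since $W_n(1)=Z_n$. So assume $m<1$, and fix $c<c'<\Phi(m)/m$. We will show that $p(\beta)\ge c$.

\smallskip\noindent\textbf{Step 1.} \emph{There are $\ell\ge1$ and $t\in\R$ such that $\pi=\P(\log M_\ell\ge t)$ satisfies}
\begin{equation}\label{eq:block}
t\ge c\ell+\frac1m\log\frac1\pi.
\end{equation}
Suppose not. Then for all $\ell$ and $t$,
\[
\P(\log M_\ell\ge t)\le\min\big\{1,\ e^{m(c\ell-t)},\ e^{\beta^2\ell/2-t}\big\},
\]
where the last bound is Markov's inequality. Choose $D>c$ with $\beta^2/2-(1-m)D\le mc$. Use the three bounds on $(-\infty,c\ell]$, $[c\ell,D\ell]$ and $[D\ell,\infty)$, respectively. This gives
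\[
\E M_\ell^m=m\int_{\R}e^{mt}\,\P(\log M_\ell\ge t)\,dt\le C\ell e^{mc\ell},
\]
with $C$ independent of $\ell$. As $mc<\Phi(m)$, this contradicts Proposition~\ref{prop:right}.

Fix $\ell$ and $t$ satisfying \eqref{eq:block}. Note that $0<\pi<1$, because $\log M_\ell$ is unbounded in both directions.

\smallskip\noindent\textbf{Step 2.} \emph{Choose the population.}
By Proposition~\ref{prop:left}, $W_N(m)\ge e^{mc'N}$ with probability tending to $1$ as $N\to\infty$. Condition on the environment up to time $N$, and assume that this event occurs.

List the values $Z_N(x)$, $x\in S^N$, in decreasing order as $z_1\ge z_2\ge\cdots$. The sum of $1/j$ over $j\le|S^N|$ is at most $L_N:=1+N\log|S|$. So there is an index $j$ with $jz_j^m\ge W_N(m)/L_N$. Let $V$ be the set of the first $j$ endpoints in the list. Then
\begin{equation}\label{eq:population}
\log Z_N(x)\ge c'N-\frac1m\log(jL_N)\quad\text{for all }x\in V.
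\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{Select a chain.}
Let $\varepsilon=m(c'-c)/2$. Let $k$ be the largest nonnegative integer with $j\pi^k\ge e^{\varepsilon N}$, and let $k=0$ if there is no such integer. In either case,
\begin{equation}\label{eq:k}
\log j-\varepsilon N-\log\frac1\pi\ \le\ k\log\frac1\pi\ \le\ N\log|S|.
\end{equation}
If $k\ge1$, apply Lemma~\ref{lem:cloud} with $T=e^{\varepsilon N}$. Since $k=O(N)$, there is a $k$-chain from $(N,x)$ for some $x\in V$, except with conditional probability $O(Ne^{-\varepsilon N/2})$. If $k=0$, such a chain exists trivially.

When the chain exists, put $n=N+k\ell$. Combining \eqref{eq:chain}--\eqref{eq:k}, we get
\begin{align*}
\log Z_n&\ge c'N-\frac1m\log(jL_N)+ck\ell+\frac km\log\frac1\pi\\
&\ge cn+\frac{c'-c}{2}N-\frac1m\log\frac{L_N}{\pi}.
\end{align*}
For large $N$ this is at least $cn$. Hence
\[
\lim_{N\to\infty}\P(\log Z_n\ge cn\text{ for some }n\ge N)=1.
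\]
Since $n^{-1}\log Z_n\to p(\beta)$ almost surely, we conclude that $p(\beta)\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
The identity in \eqref{eq:formula} follows from \eqref{eq:upper} and Proposition~\ref{prop:lower}. The bound on $m$ follows from $mp(\beta)=\Phi(m)\ge h-mb$.

For $\alpha\le m$, Jensen's inequality gives
\[
\alpha a_n\le\log\E Z_n^\alpha\le\frac\alpha m\log\E Z_n^m\le\frac\alpha m\log A_n(m).
\]
For $\alpha>m$, we have $\E M_n^\alpha\le\E Z_n^\alpha\le A_n(\alpha)$, and Proposition~\ref{prop:right} applies. Together these prove \eqref{eq:annealed}.

The sum in \eqref{eq:quenched} equals $W_n(\alpha)/Z_n^\alpha$. The case $\alpha\le m$ is thus Proposition~\ref{prop:left}. For $\alpha\ge m$, use $Z_n^\alpha\le W_n(\alpha)\le W_n(m)^{\alpha/m}$ and $\Phi(m)=mp(\beta)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:overlap}}

Fix $\alpha\in(0,m)$. Since $m$ is the smallest minimizer, $\Phi(\alpha,\beta)/\alpha>\Phi(m,\beta)/m$. By Lemma~\ref{lem:Phi}(b), this strict inequality persists when $\beta$ is replaced by a nearby $\beta'$, with $\alpha$ and $m=m(\beta)$ held fixed. Lemma~\ref{lem:Phi}(c) then forces $m(\beta')>\alpha$. So \eqref{eq:annealed} gives
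\[
\lim_{n\to\infty}\frac1{\alpha n}\log\E Z_n(\beta')^\alpha=p(\beta')\quad\text{for all $\beta'$ near $\beta$.}
\]
The functions on the left are convex in $\beta'$. Their derivatives at $\beta$ therefore converge to $p'(\beta)$.

Let $\widehat\P$ be the probability measure with density $Z_n^\alpha/\E Z_n^\alpha$, and write $\mu_{i,x}=\mu_n(\sigma_i=x)$. Gaussian integration by parts gives
\[
\E\big[g(i,x)Z_n^\alpha\mu_{i,x}\big]=\beta\,\E\big[Z_n^\alpha\big(\mu_{i,x}-(1-\alpha)\mu_{i,x}^2\big)\big].
\]
Summing over $i$ and $x$, we find that the derivatives above equal
\[
\frac1n\widehat\E\langle H_n\rangle=\beta\big(1-(1-\alpha)\widehat\E\langle\RR_{1,2}\rangle\big).
\]
Hence
\begin{equation}\label{eq:tilted}
\lim_{n\to\infty}\widehat\E\langle\RR_{1,2}\rangle=\frac q{1-\alpha}.
\end{equation}
Since $\RR_{1,2}\le1$, letting $\alpha\uparrow m$ shows that $q\le1-m$. In particular, $m<1$.

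Now let $0\le u<q/(1-m)$; negative values of $u$ are trivial. Choose $\alpha<m$ with $u<q/(1-\alpha)$, and put $T_n=\langle\one_{\{\RR_{1,2}\ge u\}}\rangle$. We have $\langle\RR_{1,2}\rangle\le u+T_n$ and $T_n\le1$. So by \eqref{eq:tilted}, there is $c>0$ such that $\widehat\P(T_n\ge c)\ge c$ for all large $n$. By H\"older's inequality and \eqref{eq:annealed},
\[
c\le\frac{(\E Z_n^m)^{\alpha/m}}{\E Z_n^\alpha}\,\P(T_n\ge c)^{1-\alpha/m}=e^{o(n)}\,\P(T_n\ge c)^{1-\alpha/m}.
\]
Thus $\P(T_n\ge c)\ge e^{-o(n)}$.

The variable $\log T_n$ is the logarithm of a two-replica partition function, taken over a nonempty set of pairs, minus $2\log Z_n$. It is therefore $4\beta\sqrt n$-Lipschitz. It is also nonpositive, so Lemma~\ref{lem:conc} gives $n^{-1}\log T_n\to0$ almost surely. \qed

\section{Proof of Theorem~\ref{thm:tight}}

Write $F_n=\log Z_n$. We compare $F_n$ with $F_{n+k}$ in two ways. The first adds $k$ steps at the end of the polymer. By \eqref{eq:increments} and Markov's inequality,
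\begin{equation}\label{eq:forward}
\P\big(F_{n+k}>F_n+\beta^2k/2+\log8\big)\le\tfrac18.
\end{equation}
The second adds them at the beginning.

\begin{lemma}\label{lem:backward}
Suppose that $\P(F_n\ge t)\ge w>0$. Let $k\ge1$ and $r\ge0$, and let $G_k$ be a centered Gaussian variable of variance $k$. Then
\[
\P(F_{n+k}\ge t-bk-\beta r)\ge\big(1-\rho^{2k}/w\big)\,\P(G_k\ge-r).
\]
\end{lemma}

\begin{proof}
Let
\[
X=\sum_xK_k(x)\one_{\{\log Z_{k,k+n}(x,\star)\ge t\}}.
\]
Then $\E X\ge w$, and $\Var X\le\rho^{2k}\E X$ by Lemma~\ref{lem:gap}. So $\P(X=0)\le\rho^{2k}/w$.

On $\{X>0\}$, choose a site $x$ that contributes to $X$, and a path of length $k$ from $o$ to $x$. Make both choices using only the environment after time $k$. Given that environment, the energy of the chosen path has the law of $G_k$. Its probability under $P_k$ is at least $e^{-bk}$. The lemma follows.
\end{proof}

Let $u_n=\sup\{t:\P(F_n\ge t)\ge1/4\}$, so that $\P(F_n\ge u_n)\ge1/4$ and $u_0=0$. Put $D=b+\beta^2/2$.

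We begin with the upper tail. Let $k\ge1$, and suppose that $\P(F_n\ge t)\ge8\rho^{2k}$. Lemma~\ref{lem:backward} with $r=0$ gives $\P(F_{n+k}\ge t-bk)\ge7/16$. By \eqref{eq:forward},
\[
\P(F_n\ge t-Dk-\log8)\ge\tfrac5{16},
\]
and so $t\le u_n+Dk+\log8$. We have shown that
\begin{equation}\label{eq:uppertail}
\P(F_n>u_n+Dk+\log8)\le8\rho^{2k}\quad\text{for all }n\ge0,\ k\ge1.
\end{equation}

Fix $k_0$ with $8\rho^{2k_0}\le1/16$, and let $C_0=Dk_0+2\log8$. By \eqref{eq:forward} and \eqref{eq:uppertail}, $F_{n+k}$ exceeds $u_n+\beta^2k/2+C_0$ with probability at most $3/16$. Hence
\begin{equation}\label{eq:quantiles}
u_{n+k}\le u_n+\beta^2k/2+C_0.
\end{equation}

For the lower tail, first let $1\le k\le n$. Apply Lemma~\ref{lem:backward} with $n-k$ in place of $n$, and with $t=u_{n-k}$, $w=1/4$ and $r=k$. In view of \eqref{eq:quantiles}, we obtain
\begin{equation}\label{eq:lowertail}
\P\big(F_n<u_n-C_0-(D+\beta)k\big)\le4\rho^{2k}+e^{-k/2}.
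\end{equation}
The same bound holds for $k>n$. Indeed, $u_n\le\beta^2n/2+C_0$ by \eqref{eq:quantiles}, and $F_n\ge-bn+\beta H_n(\sigma)$ for any fixed path $\sigma$.

By \eqref{eq:uppertail} and \eqref{eq:lowertail}, $|F_n-u_n|$ has an exponential tail, uniformly in $n$. In particular $|a_n-u_n|$ is bounded, and the theorem follows. \qed

\section{Proof of Theorem~\ref{thm:split} and Corollary~\ref{cor:rsb}}

Let $1\le\ell\le n$. For $x\in\Gamma$, let $\nu^x$ be the polymer measure on paths $(\sigma_\ell,\dots,\sigma_n)$ with $\sigma_\ell=x$. Its normalizing constant is $Z_{\ell,n}(x,\star)$. Define
\[
\nu=\sum_xK_\ell(x)\nu^x,\qquad
Y_x=\frac{Z_\ell(x)}{K_\ell(x)}\cdot\frac{Z_{\ell,n}(x,\star)}{Z_n}\quad(x\in S^\ell).
\]
Under $\mu_n$, the law of $(\sigma_\ell,\dots,\sigma_n)$ has density $Y_{\sigma_\ell}$ with respect to $\nu$. We say that two paths \emph{meet} if they are at the same site at some time in $[\ell,n]$.

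\subsection{Two estimates}

\begin{lemma}\label{lem:meet}
$\E\,\nu^{\otimes2}(\text{the two paths meet})\le\rho^{2\ell}$.
\end{lemma}

\begin{proof}
Given the environment, $\nu^x$ is the law of a Markov chain. Its transition probability from $(i,z)$ to $(i+1,z')$ is
\[
K(z^{-1}z')\,e^{\beta g(i+1,z')}\,\frac{Z_{i+1,n}(z',\star)}{Z_{i,n}(z,\star)},
\]
which does not depend on $x$. Run chains from $x$ and $y$ independently until they meet, and together afterwards. This is a coupling of $\nu^x$ and $\nu^y$. Writing $\eta^x(z)=\nu^x(\sigma_n=z)$, we deduce that
\[
\nu^x\otimes\nu^y(\text{the paths meet})\le\sum_z\min\{\eta^x(z),\eta^y(z)\}\le\sum_z\sqrt{\eta^x(z)\eta^y(z)}.
\]
The quantity in the lemma is therefore at most
\begin{equation}\label{eq:affinity}
\sum_z\E\Big(\sum_xK_\ell(x)\sqrt{\eta^x(z)}\Big)^2.
\end{equation}

Let $v(w)=\sqrt{\eta^w(o)}$. For each $z$, the family $(\eta^x(z))_x$ has the same law as $(\eta^{z^{-1}x}(o))_x$. So \eqref{eq:affinity} equals
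\[
\sum_z\E\big[(P^\ell v)(z^{-1})^2\big]=\E\|P^\ell v\|^2\le\rho^{2\ell}\,\E\|v\|^2.
\]
Using invariance once more, $\E\|v\|^2=\sum_w\E\eta^w(o)=\sum_w\E\eta^o(w^{-1})=1$.
\end{proof}

\begin{lemma}\label{lem:density}
Let $C_1=2+\beta+\beta^2/2$. There are $c_1,C_2>0$, independent of $\ell$ and $n$, such that
\[
\E\,\nu\big(Y_{\sigma_\ell}<e^{-C_1\ell}\big)\le C_2e^{-c_1\ell}.
\]
\end{lemma}

\begin{proof}
Under $\nu$, the site $\sigma_\ell$ has the deterministic law $K_\ell$. So it is enough to bound $\P(Y_x<e^{-C_1\ell})$ for each $x\in S^\ell$.

By Jensen's inequality, $\log(Z_\ell(x)/K_\ell(x))$ is at least the average of $\beta H_\ell$ under $P_\ell(\,\cdot\mid\sigma_\ell=x)$. This average is a centered Gaussian variable of variance at most $\beta^2\ell$. It is less than $-\beta\ell$ with probability at most $e^{-\ell/2}$.

By Theorem~\ref{thm:tight}, except with probability $2Ce^{-c\ell}$, we have
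\[
\log Z_{\ell,n}(x,\star)\ge a_{n-\ell}-\ell\qquad\text{and}\qquad\log Z_n\le a_n+\ell.
\]
Finally, $a_n-a_{n-\ell}\le\beta^2\ell/2$ by \eqref{eq:increments}. Together these bounds give $\log Y_x\ge-C_1\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}
For part (a), restrict to the event that all $j$ paths have density at least $e^{-C_1\ell}$. By Lemmas~\ref{lem:meet} and~\ref{lem:density}, the probability in question is at least
\[
e^{-C_1\ell j}\big(1-jC_2e^{-c_1\ell}-j^2\rho^{2\ell}\big).
\]
This bound does not depend on $n$, and it is positive for large $\ell$.

For part (b), let $\ell$ be the largest integer with $e^{-C_1\ell}/4>\varepsilon$. By the two lemmas and Markov's inequality, with probability at least $1-4C_2e^{-c_1\ell}-\rho^\ell$ we have
\begin{equation}\label{eq:event}
\nu\big(Y_{\sigma_\ell}<e^{-C_1\ell}\big)\le\tfrac14,\qquad
\nu^{\otimes2}(\text{the two paths meet})\le\rho^\ell.
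\end{equation}
Assume \eqref{eq:event}. Then $\nu(\sigma_i=z)\le\rho^{\ell/2}$ for every $i\in[\ell,n]$ and $z\in\Gamma$.

Let $n\ge2\ell/\delta$, and let $\zeta$ be any sequence. A path in $\BB(\zeta,\delta)$ agrees with $\zeta$ at $\delta n/2$ or more of the times in $[\ell,n]$. By Markov's inequality, this last event has $\nu$-probability at most $2\rho^{\ell/2}/\delta$.

Suppose that $k/\delta\le\rho^{-\ell/2}/4$. Then any union of $k$ such events has $\nu$-probability at most $1/2$. By \eqref{eq:event}, its complement contains a set of $\nu$-probability at least $1/4$ on which $Y_{\sigma_\ell}\ge e^{-C_1\ell}$. Therefore, for all $\zeta^1,\dots,\zeta^k$,
\[
\mu_n\Big(\bigcup_{i=1}^k\BB(\zeta^i,\delta)\Big)\le1-\tfrac14e^{-C_1\ell}<1-\varepsilon.
\]
Since $\ell=C_1^{-1}\log(1/\varepsilon)+O(1)$, there is $c>0$ such that
\[
\rho^{-\ell/2}/4\ge\varepsilon^{-c}\qquad\text{and}\qquad4C_2e^{-c_1\ell}+\rho^\ell\le\varepsilon^c
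\]
for all small $\varepsilon$. This proves (b). \qed

\subsection{Proof of Corollary~\ref{cor:rsb}}
By Theorem~\ref{thm:split}(a) with $j=2$, the event $\{\RR_{1,2}\le\ell/n\}$ has probability at least $c_2$ under $\E\mu_n^{\otimes2}$. Every limit law therefore has an atom of mass at least $c_2$ at zero. Its mean is $q$, so
\begin{equation}\label{eq:variance}
\liminf_{n\to\infty}\big(\E\langle\RR_{1,2}^2\rangle-q^2\big)\ge c_2q^2.
\end{equation}

The last claim follows from the first-order Ghirlanda--Guerra identities \cite{GG}, whose derivation we recall. By \cite[Lemma 3.11]{BC}, $\E\langle|H_n/n-p'(\beta)|\rangle\to0$ at every point of differentiability of $p$. Let $f$ be a bounded function of the overlaps of $j$ replicas. Gaussian integration by parts gives
\[
\frac1n\E\langle fH_n(\sigma^1)\rangle=\beta\,\E\Big\langle f\Big(1+\sum_{i=2}^j\RR_{1,i}-j\RR_{1,j+1}\Big)\Big\rangle.
\]
The left side is $p'(\beta)\E\langle f\rangle+o(1)$. Hence
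\[
j\,\E\langle f\RR_{1,j+1}\rangle=q\,\E\langle f\rangle+\sum_{i=2}^j\E\langle f\RR_{1,i}\rangle+o(1).
\]
Take first $j=2$ and $f=\RR_{1,2}$, and then $j=3$ and $f=\RR_{2,3}$. We get
\begin{align*}
2\,\E\langle\RR_{1,2}\RR_{1,3}\rangle&=q^2+\E\langle\RR_{1,2}^2\rangle+o(1),\\
3\,\E\big[\langle\RR_{1,2}\rangle^2\big]&=q^2+2\,\E\langle\RR_{1,2}\RR_{1,3}\rangle+o(1).
\end{align*}
It follows that $\Var\langle\RR_{1,2}\rangle=\frac13\big(\E\langle\RR_{1,2}^2\rangle-q^2\big)+o(1)$, and \eqref{eq:variance} completes the proof. \qed

\end{document}
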